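# The giant component of the hyperbolic random graph appears discontinuously at average degree 8√2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Place $N$ uniform points in a hyperbolic disc of radius $R=2\log(N/\nu)$ and join pairs at distance at most $R$. We prove that this graph has a giant component if and only if $\nu\ge\pi\sqrt2$. This determines the critical value and proves the conjecture of Fountoulakis and Müller that the giant is present at criticality. We also find the order of the second largest component whenever there is a giant; at criticality it is $N/\log^2N$. The method gives a discontinuous transition for a class of one-dimensional random connection models, and shows that the critical value of rainbow percolation is exactly $2$.

## 1. Introduction

In the model of Krioukov et al. [10], $N$ independent points are placed in a hyperbolic disc of radius $R=2\log(N/\nu)$, with uniform angles and radial density proportional to $\sinh(\alpha r)$. Points at distance at most $R$ are joined. Let $\mathcal C_1$ and $\mathcal C_2$ be the two largest components.

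### Previous results

Bode, Fountoulakis and Müller [2] showed that there is a giant component for $\alpha<1$ and none for $\alpha>1$, whatever the value of $\nu$. A transition in $\nu$ occurs only at $\alpha=1$, where the points are uniform and the average degree tends to $8\nu/\pi$ [7]. Their results place this transition between $\pi/8$ and $20\pi$.

Fountoulakis and Müller [4] proved that $|\mathcal C_1|/N\to c(\alpha,\nu)$ and $|\mathcal C_2|/N\to0$ in probability. They also showed that there is a value $\nu_{\rm crit}$ such that $c(1,\nu)=0$ below it and $c(1,\nu)>0$ above it. They did not determine $\nu_{\rm crit}$, and they **conjectured that $c(1,\nu_{\rm crit})>0$**. For $\alpha=1$, Kiwi and Mitsche [9] proved that $|\mathcal C_2|=\Omega(N^b)$ for some $b>0$.

Gracar and Lees [5] recently studied a related model on the line, *rainbow percolation*. They proved that its critical value lies in $[1,31]$, and their simulations place it near $2$. They left open whether the percolation density jumps there. They also proved that the age-dependent random connection model on the line has a nontrivial transition.

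### New results

Throughout, $\alpha=1$.

**Theorem 1.** *We have $c(1,\nu)>0$ if and only if $\nu\ge\pi\sqrt2$. Thus $\nu_{\rm crit}=\pi\sqrt2$ and $c(1,\nu_{\rm crit})>0$.*

We deduce this from a result on the line. Let $\Pi^*$ be a Poisson process on $\mathbb R\times(0,\infty)$ with intensity $2\lambda w^{-3}\,dx\,dw$. We call $x$ the *position* and $w$ the *weight* of a vertex. Let $\Pi$ consist of the vertices with $w\ge1$.

Call a kernel $K:(0,\infty)^2\to(0,\infty)$ *admissible* if it is symmetric, nondecreasing in each variable, and for some $\sigma\in(0,1)$ satisfies
$$K(aw,aw')=a^2K(w,w'),\qquad K(1,1)=1,\qquad K(1,w)\le w^{2\sigma}\quad(w\ge1).$$
Join two vertices if $|x-x'|<K(w,w')$. This defines a graph $\Gamma^*$ on $\Pi^*$ and a graph $\Gamma$ on $\Pi$.

The kernels $\min(w,w')^{2-2a}\max(w,w')^{2a}$ with $0\le a<1$ are admissible. They give the age-dependent random connection models with indicator profile. The case $a=0$ is rainbow percolation. Our $\lambda$ is the product $\lambda\beta$ of [5].

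**Theorem 2.** *For every admissible kernel there is $\lambda_c\in(0,\infty)$ such that, almost surely, $\Gamma$ has an infinite component if $\lambda\ge\lambda_c$ and none if $\lambda<\lambda_c$. In particular, the percolation density jumps at $\lambda_c$. Moreover:*

1. *$\lambda_c=\sqrt2$ for $K(w,w')=ww'$;*
2. *$\lambda_c=2$ for $K(w,w')=\min(w,w')^2$.*

Theorem 1 follows from Theorem 2 and the following results of [4], stated there in the coordinate $y=2\log w$. For $K=ww'$, let $\theta(y;\lambda)$ be the probability that an added vertex $(0,e^{y/2})$ lies in an infinite component. Then
$$c(1,\nu)=\int_0^\infty\theta(y;\nu/\pi)\,e^{-y}\,dy .$$
Moreover, $\theta(\cdot\,;\lambda)$ is everywhere positive if $\Gamma$ almost surely has an infinite component, and is identically zero otherwise.

For the last result, let $t_i$ have density $\lambda e^{-\lambda t}$ and $s_i$ have density $\lambda^2se^{-\lambda s}$ on $(0,\infty)$, all independent. Put $\kappa=2/\lambda^2$ and
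$$b_0=d_0=1,\qquad d_i=d_{i-1}+t_ib_{i-1},\qquad b_i=b_{i-1}+s_id_i. \tag{1}$$
We write $X_N=\Theta_{\mathbb P}(a_N)$ if both $X_N/a_N$ and its reciprocal are bounded in probability as $N\to\infty$.

**Theorem 3.** *If $\nu=\pi\sqrt2$, then $|\mathcal C_2|=\Theta_{\mathbb P}(N/\log^2N)$. If $\nu>\pi\sqrt2$, then $|\mathcal C_2|=\Theta_{\mathbb P}(N^{1/(1+q_*)})$, where $\lambda=\nu/\pi$ and*
$$q_*=\sup\Big\{q\ge0:\ \sum_n\kappa^n\,\mathbb E\,d_n^{\,q}<\infty\Big\}\in(0,\infty).$$
*For example, $|\mathcal C_2|=\Theta_{\mathbb P}(\sqrt N)$ at $\nu=2\pi$.*

### Method and credit

Like Candellero and Fountoulakis [3] in their work on clustering, we treat $e^{(R-r)/2}$ as a weight, so that adjacency becomes a product rule. They set aside *atypical* vertices, whose weight exceeds roughly the square root of the system size, and compute first and second moments for the rest.

We make a similar split at every length scale and count cut points. The split makes different scales independent up to constants, which reduces percolation to a single exponent (Sections 2 and 3). We compute the critical points in Sections 4 and 5.

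Cut points are classical in $1/r^2$ percolation, where Aizenman and Newman [1] proved discontinuity for independent edges. They are also used in [5], together with a second moment argument. Conditioning on the leftmost cut is an idea from random covering, due to Janson and Kahane (see [8, Ch. 11]). Following a Poisson convex hull one corner at a time goes back to Groeneboom [6].

**Conventions.** Constants $c,C>0$ may depend on $K$ and $\lambda$. A vertex is *over* a set if its position lies in that set. An edge *spans* $z$ if $z$ lies strictly between the positions of its endpoints. *Mass* means intensity measure, so $I\times(W,\infty)$ has mass $\lambda|I|/W^2$. The scaling $(x,w)\mapsto(a^2x,aw)$ preserves the law of $\Gamma^*$. We ignore null events, and "a.a.s." means with probability tending to $1$.

We use the multivariate Mecke formula and the Harris inequality, which says that decreasing events of a Poisson process are positively correlated [11].

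## 2. The cut exponent

In Sections 2 and 3, $K$ is any admissible kernel.

For a bounded interval $I$ and $L>0$, call a vertex $(x,w)$ *typical* if
$$w^2\le L\max\big(1,\operatorname{dist}(x,I)/L\big)^{1/\sigma}.$$
Let $S(I,L)$ be the decreasing event that all vertices of $\Pi^*$ are typical.

**Lemma 4.** *We have $\mathbb P(S(I,L))=\exp\big(-\lambda(|I|/L+2/(1-\sigma))\big)$. On $S(I,L)$, every edge of $\Gamma^*$ with an endpoint over $I$ has length less than $L$.*

*Proof.* The atypical region has mass $\lambda(|I|+2L)/L+2\lambda\int_1^\infty m^{-1/\sigma}dm$, which gives the formula. If the other endpoint of the edge is at distance $D$ from $I$, then the length is at least $D$ and strictly less than
$$L\,K\big(1,\max(1,D/L)^{1/(2\sigma)}\big)\le\max(L,D).$$
Hence it is less than $L$. ∎

A *bridge at scale* $\ell\ge1$ is a pair of vertices of weight greater than $2\sqrt\ell$, one over $[-2\ell,-\ell]$ and one over $[\ell,2\ell]$. A bridge is an edge of $\Gamma$. One exists with probability $p_0=(1-e^{-\lambda/4})^2$.

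Let $A(\ell,L)$ be the event that no edge of $\Gamma$ joins $[-L,-\ell]$ to $[\ell,L]$. Define $A^*(\ell,L)$ in the same way for $\Gamma^*$.

**Lemma 5.** *There is a continuous increasing bijection $\lambda\mapsto\gamma(\lambda)$ of $(0,\infty)$ with the following properties.*

*(a) $\mathbb P(A(\ell,L))\le C(\ell/L)^\gamma$ for $1\le\ell\le L$.*

*(b) For $L\ge1$, with probability at least $cL^{-\gamma}$, no vertex of $\Pi^*$ over $[-L,0]$ is adjacent to a vertex of $\Pi$ over $[0,\infty)$.*

*Proof.* Put $f(L)=\mathbb P(A^*(1,L))$. By scaling, $\mathbb P(A^*(\ell,L))=f(L/\ell)$. For $L,M\ge1$, Lemma 4 gives
$$A^*(1,L)\cap A^*(L,LM)\cap S([-L,L],L)\subseteq A^*(1,LM)\subseteq A^*(1,L)\cap A^*(L,LM).$$
Put $a=2+2/(1-\sigma)$. By the Harris inequality and independence,
$$e^{-a\lambda}f(L)f(M)\le f(LM)\le f(L)f(M).$$
We have $f(L)>0$, since with positive probability no weight over $[-L,L]$ exceeds $1$. Also $f(2)\le1-p_0$. Fekete's lemma therefore gives $\gamma\in(0,\infty)$ with
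$$L^{-\gamma}\le f(L)\le e^{a\lambda}L^{-\gamma}. \tag{2}$$

On $S(\{0\},1)$, every vertex $(x,w)$ with $|x|\ge1$ has $K(1,w)\le|x|$. It therefore has no neighbour of weight less than $1$ on the other side of $0$. So $A(\ell,L)\cap S(\{0\},1)\subseteq A^*(\ell,L)$, and (a) follows from the Harris inequality.

For (b), apply the Harris inequality to $A^*(1,L)$, $S([-1,0],1)$, $S([-L,0],L)$ and the event that $\Pi$ has no vertex over $[0,1]$. Together these imply the event in (b).

It remains to study the dependence on $\lambda$. If weights below $\varepsilon<1$ are ignored, $A^*(1,L)$ depends on a region of finite mass, so its probability is continuous in $\lambda$. Ignoring them matters only if some vertex over $[-L,L]$ has $K(\varepsilon,w)>2$, which forces $w>\varepsilon^{-(1-\sigma)/\sigma}$. The probability of this tends to $0$ with $\varepsilon$, locally uniformly in $\lambda$. So $f(L)$ is continuous in $\lambda$. By (2), $\gamma$ is the locally uniform limit of $-\log f(L)/\log L$, and is also continuous.

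Superposing independent processes gives $f_{\lambda+\lambda'}\le f_\lambda f_{\lambda'}$, so $\gamma(\lambda+\lambda')\ge\gamma(\lambda)+\gamma(\lambda')$. Hence $\gamma$ is strictly increasing, with limits $0$ and $\infty$. ∎

Call $z\in\mathbb Z$ an *$L$-cut* if no edge of $\Gamma$ of length at most $L$ spans $z$. This event is decreasing and depends only on the vertices over $[z-L,z+L]$. By Lemma 5,
$$\mathbb P(z\text{ is an }L\text{-cut})\asymp L^{-\gamma}\qquad(L\ge1). \tag{3}$$

## 3. Percolation occurs exactly when $\gamma\ge1$

For a positive integer $L$, let $\psi(L)$ be the probability that $\{1,\dots,L\}$ contains an $L$-cut.

**Proposition 6.** *With $h(L)=\sum_{d=1}^Ld^{-\gamma}$,*
$$\psi(L)\asymp\frac{L^{1-\gamma}}{h(L)}\asymp\begin{cases}1,&\gamma<1,\\ 1/\log(2L),&\gamma=1,\\ L^{1-\gamma},&\gamma>1.\end{cases}$$

*Proof. Lower bound.* Let $Z$ count the $L$-cuts in $\{1,\dots,L\}$, so that $\mathbb EZ\asymp L^{1-\gamma}$. Suppose $z$ and $z+d$ are both $L$-cuts, where $1\le d\le L$, and put $m=z+d/2$. Then:

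- no edge joins $[z-d/2,z]$ to $[z,z+d/2]$;
- the same holds with $z+d$ in place of $z$;
- if $d\le L/2$, no edge joins $[m-L/2,m-d]$ to $[m+d,m+L/2]$.

These events are independent. By Lemma 5(a), their intersection has probability at most $Cd^{-2\gamma}(d/L)^\gamma$. Hence $\mathbb EZ^2\le CL^{1-\gamma}h(L)$. Now use $\psi(L)\ge(\mathbb EZ)^2/\mathbb EZ^2$.

*Upper bound.* Let $\xi$ be the least $L$-cut in $\{1,\dots,L\}$, if there is one. Then
$$\{\xi=z\}=E_z\cap\{z\text{ is an }L\text{-cut}\},$$
where $E_z$ says that each of $1,\dots,z-1$ is spanned by an edge of length at most $L$ lying entirely to the left of $z$.

Let $Q_{z,d}$ be the event that no edge of $\Gamma$ joins $[z,z+d]$ to $[z+d,\infty)$. It has probability at least $cd^{-\gamma}$ by Lemma 5(b). If it holds and $z$ is an $L$-cut, then $z+d$ is an $L$-cut.

Condition on the vertices to the left of $z$. They determine $E_z$ and are independent of $Q_{z,d}$. The Harris inequality for the remaining vertices gives
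$$\mathbb P(\xi=z,\ z+d\text{ is an }L\text{-cut})\ge cd^{-\gamma}\,\mathbb P(\xi=z).$$
Sum over $1\le z,d\le L$. The expected number of $L$-cuts in $\{1,\dots,2L\}$ is then at least $c\,h(L)\psi(L)$. By (3), it is at most $CL^{1-\gamma}$. ∎

The *span* of a finite component is the smallest interval containing its positions. Versions of part (a) below appear in [4, 5].

**Lemma 7.** *(a) Two edges whose endpoints interleave induce a connected graph on their four endpoints.*

*(b) If a finite component of $\Gamma$ has span $[a,b]$ with $b-a\ge L$, then $\lfloor a\rfloor$ and $\lceil b\rceil$ are $L$-cuts.*

*Proof.* (a) Let the endpoints be $p_1,p_2,p_3,p_4$ from left to right, with edges $p_1p_3$ and $p_2p_4$. If $p_2$ is at least as heavy as $p_3$, monotonicity of $K$ makes $p_1p_2$ an edge. Otherwise $p_3p_4$ is an edge.

(b) Suppose an edge has exactly one endpoint $p$ over $[a,b]$. Then $p$ is not in the component, so some edge of the component spans the position of $p$. These two edges interleave, contradicting (a). So there is no such edge.

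Vertices of $\Pi$ at distance less than $1$ are adjacent, so no vertex lies over $(b,\lceil b\rceil]$. An edge of length at most $L$ spanning $\lceil b\rceil$ would therefore have exactly one endpoint over $[a,b]$. The argument for $\lfloor a\rfloor$ is symmetric. ∎

**Proposition 8.** *Almost surely, $\Gamma$ has an infinite component if $\gamma\ge1$ and none if $\gamma<1$.*

*Proof.* Suppose $\gamma<1$. By the Harris inequality, with probability at least $c\psi(L)^2\ge c'$, there are $L$-cuts in both $[-2L,-L-1]$ and $[L+1,2L]$, and $S([-2L,2L],L)$ holds. Then no edge leaves the interval between the cuts, so no infinite component meets $[-L,L]$.

By ergodicity under translations, an infinite component exists with probability $0$ or $1$. In the second case one would meet $[-L,L]$ with probability tending to $1$. So the probability is $0$.

Now suppose $\gamma\ge1$. Let $W_L$ be the event that some finite component has a span that contains $0$ and has length in $[8L,16L)$. Partition $\mathbb Z$ into blocks of $L$ consecutive integers. On $W_L$, Lemma 7 gives two $L$-cuts at distance at least $8L$, lying in one of a bounded number of pairs of blocks. For each such pair, the events that the two blocks contain cuts are independent. Hence
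$$\mathbb P(W_L)\le C\psi(L)^2 .$$
By Proposition 6, $\mathbb P(W_{2^k})=O(k^{-2})$. So almost surely only finitely many $W_{2^k}$ occur.

On the other hand, bridges at the scales $2^k$ exist independently, each with probability $p_0$. So arbitrarily long edges span $0$. If all of them lay in finite components, infinitely many $W_{2^k}$ would occur. ∎

Together with Lemma 5, this proves the general statement of Theorem 2, with $\lambda_c$ the unique solution of $\gamma(\lambda)=1$. The percolation density at $\lambda_c$ is positive by stationarity.

## 4. The product kernel: $\lambda_c=\sqrt2$

Let $K=ww'$. Add two vertices of weight $1$: $v_0$ at position $0$ and $u_0$ at position $1$. For $z\in(0,1)$ and $B>1$, define two sets:

- $\mathcal L$ consists of $v_0$ and all vertices of $\Pi^*$ over $(0,z)$;
- $\mathcal R$ consists of $u_0$ and all vertices of $\Pi^*$ over $(z,1)$ of weight at least $1/B$.

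Let $F(z,B)$ be the event that no edge joins $\mathcal L$ to $\mathcal R$, and put
$$J(B)=\int_0^1\mathbb P(F(z,B))\,dz,\qquad M(q)=\int_1^\infty B^{1+q}J(B)\,dB .$$

**Lemma 9.** *$M(q)<\infty$ if and only if $q<2\gamma-2$.*

*Proof.* Let $z\in[1/3,2/3]$. If no Poisson vertex over $[0,1]$ has weight above $1/3$, then no edge between $\mathcal L$ and $\mathcal R$ uses $u_0$ or $v_0$. Scale positions by $B^2$ and weights by $B$. Lemma 5(b) and the Harris inequality give $J(B)\ge cB^{-2\gamma}$.

For the upper bound, fix $\eta\in(0,1)$, put $\delta=B^{-\eta}$, and let $B$ be large. For $z\in[\delta,1-\delta]$, Lemma 5(a) gives $\mathbb P(F(z,B))\le C(B^2\delta)^{-\gamma}$. For $z<\delta$, any vertex over $[\delta,2\delta]$ of weight above $2\delta$ belongs to $\mathcal R$ and is adjacent to $v_0$. So $\mathbb P(F(z,B))\le e^{-\lambda/(4\delta)}$. The same bound holds for $z>1-\delta$, using $u_0$.

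Thus $J(B)=O(B^{-(2-\eta)\gamma})$ for every $\eta\in(0,1)$, and the lemma follows. ∎

The function $J$ can be computed exactly.

**Proposition 10.** *With $\kappa=2/\lambda^2$ and the variables in (1),*
$$J(B)=\frac1\lambda\sum_{n\ge0}\kappa^n\,\mathbb E\left[\frac{\mathbf 1\{b_n\le B\}}{d_{n+1}^2}\exp\Big(-\lambda\,\frac{2B-b_n}{d_{n+1}}\Big)\right].$$

*Proof.* **Step 1: coordinates.** Identify the vertex $(x,w)$ with the vector $(x/w,1/w)$. The Jacobian has absolute value $w^{-3}$, so the intensity becomes $2\lambda$ times Lebesgue measure. The determinant of two vertices is
$$[u,v]=\frac{x(u)-x(v)}{w(u)w(v)},$$
and they are adjacent exactly when $|[u,v]|<1$. Sums of vertices below are vector sums.

To a vertex $v$ associate the line $\ell_v=\{w=(x-x(v))/w(v)\}$ in the $(x,w)$-plane. A vertex $u$ lies on $\ell_v$ exactly when $[u,v]=1$. A vertex to the right of $v$ is adjacent to $v$ exactly when it lies strictly above $\ell_v$.

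**Step 2: chains.** Positive numbers $t_1,s_1,\dots,t_n,s_n,t_{n+1}$ define a *chain* by
$$v_i=v_{i-1}+t_iu_{i-1},\qquad u_i=u_{i-1}+s_iv_i .$$
Since $[u_0,v_0]=1$, we have $[u_i,v_i]=[u_i,v_{i+1}]=1$ for $0\le i\le n$. The second coordinates of $u_i$ and $v_i$ are the numbers $b_i$ and $d_i$ of (1). Also
$$0=x(v_0)<\dots<x(v_{n+1})<x(u_n)<\dots<x(u_0)=1 .$$
Say that the chain *ends at* $z=x(v_{n+1})$. Given the first $2n$ parameters, $t_{n+1}\mapsto z$ is a bijection onto $(x(v_n),x(u_n))$, and differentiation gives
$$dz=d_{n+1}^{-2}\,dt_{n+1}. \tag{4}$$
Next, $u_i=(1+s_it_i)u_{i-1}+s_iv_{i-1}$ and $[u_{i-1},v_{i-1}]=1$. So, given the earlier parameters, the intensity of $u_i$ is
$$2\lambda\,s_i\,ds_i\,dt_i . \tag{5}$$

For a chain ending at $z$, consider the polygonal line through $(z,0),u_n,\dots,u_0$ in the $(x,w)$-plane. Its segments lie on $\ell_{v_{n+1}},\dots,\ell_{v_1}$, with slopes $d_{n+1}>\dots>d_1>1$.

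Conversely, every concave polygonal graph from $(z,0)$ to $u_0$ with slopes greater than $1$ comes from exactly one chain. To see this, define $v_i$ so that $\ell_{v_i}$ contains the $i$th segment from the right. The relations $[u_i,v_i]=[u_i,v_{i+1}]=1$ make $v_i-v_{i-1}$ a multiple of $u_{i-1}$, and $u_i-u_{i-1}$ a multiple of $v_i$. Comparing second coordinates shows that both multiples are positive.

**Step 3: decomposition of $F(z,B)$.** Take the least concave majorant of the finite set $\mathcal R\cup\{(z,0)\}$. A vertex $v\in\mathcal L$ has no neighbour in $\mathcal R$ exactly when this majorant lies on or below $\ell_v$.

For $v=v_0$, this says that the rightmost slope is at least $1$. Equality has probability zero, so the majorant must come from a chain ending at $z$. For $v$ over $(x(v_i),x(v_{i+1}))$, the tangent to the majorant from $(x(v),0)$ touches it at $u_i$. So the condition on $v$ is $[u_i,v]\ge1$.

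Thus $F(z,B)$ occurs exactly when there is a chain ending at $z$, with $u_1,\dots,u_n\in\Pi^*$ and $b_n\le B$, for which the following disjoint regions contain no Poisson vertex. Such a chain is unique, because it describes the majorant.

1. For $0\le i\le n$, the region over $(x(v_i),x(v_{i+1}))$ where $[u_i,v]<1$. In vector coordinates this is the triangle $0,v_i,v_{i+1}$. It has area $t_{i+1}/2$ and mass $\lambda t_{i+1}$.

2. For $1\le i\le n$, the region above the segment $u_iu_{i-1}$. In vector coordinates this is the triangle $0,u_{i-1},u_i$, of mass $\lambda s_i$. All its weights are at least $1/B$, since $b_n\le B$.

3. The region above the segment from $(z,0)$ to $u_n$ where $w\ge1/B$. Its mass is
$$\frac{\lambda}{d_{n+1}}\int_0^{1/b_n}\min(B^2,w^{-2})\,dw=\lambda\,\frac{2B-b_n}{d_{n+1}} .$$

**Step 4: integration.** Apply the Mecke formula to $(u_1,\dots,u_n)$ using (5), and integrate over $z$ using (4). Each $i\le n$ contributes
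$$2\lambda s_ie^{-\lambda(s_i+t_i)}\,ds_i\,dt_i=\kappa\,\big(\lambda^2s_ie^{-\lambda s_i}ds_i\big)\big(\lambda e^{-\lambda t_i}dt_i\big).$$
The last parameter contributes $d_{n+1}^{-2}e^{-\lambda t_{n+1}}dt_{n+1}$, and region 3 gives the remaining exponential. ∎

**Proof of Theorem 2(1).** Let $q>-2$. Substituting $B=d_{n+1}y$ in Proposition 10 gives
$$M(q)=\frac1\lambda\sum_{n\ge0}\kappa^n\,\mathbb E\Big[d_{n+1}^{\,q}\,H_q\Big(\frac{b_n}{d_{n+1}}\Big)\Big],\qquad H_q(r)=\int_r^\infty y^{1+q}e^{-\lambda(2y-r)}\,dy .$$
The function $H_q$ is at most $\int_0^\infty y^{1+q}e^{-\lambda y}dy<\infty$, and it is bounded away from zero on $[0,1]$.

If $t_{n+1}\ge1$, then $b_n/d_{n+1}\le1$. For $q\ge0$, the memoryless property gives $\mathbb E[d_{n+1}^{\,q};\,t_{n+1}\ge1]\ge e^{-\lambda}\mathbb E\,d_{n+1}^{\,q}$. Therefore
$$M(q)<\infty\iff\sum_n\kappa^n\,\mathbb E\,d_n^{\,q}<\infty\qquad(q\ge0), \tag{6}$$
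and the implication from right to left also holds for $-2<q<0$.

Take $\lambda=\sqrt2$, so that $\kappa=1$. Then $M(0)=\infty$, and Lemma 9 gives $\gamma\le1$.

For $n\ge1$ we have $d_{n+1}\ge d_n(1+s_nt_{n+1})$, and the factors $1+s_nt_{n+1}$ are i.i.d. So $\mathbb E\,d_n^{\,q}$ decays geometrically for every $q<0$. Thus $M(q)<\infty$ for all $q\in(-2,0)$, and Lemma 9 gives $\gamma\ge1$.

Hence $\gamma(\sqrt2)=1$. This proves Theorem 2(1), and with it Theorem 1. ∎

For $\lambda>\sqrt2$ we have $\gamma>1$, and Lemma 9 and (6) give
$$q_*=2\gamma-2. \tag{7}$$
At $\lambda=2$, the means in (1) evolve by $(d,b)\mapsto(d+b/2,\ d+3b/2)$. So $\mathbb E\,d_n\asymp2^n=\kappa^{-n}$, and Jensen's inequality gives $q_*=1$.

## 5. The minimum kernel: $\lambda_c=2$

**Proof of Theorem 2(2).** Let $K=\min(w,w')^2$ and write $\rho=w^2$. The intensity is $\lambda\rho^{-2}dx\,d\rho$. Let $P(L)$ be the probability that no edge between vertices with $1\le\rho\le L$ spans $0$.

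This event holds if $0$ is an $L$-cut. Conversely, it implies that $0$ is an $L$-cut provided no vertex over $[-L,L]$ has $\rho>L$. The latter is an independent event of probability $e^{-2\lambda}$. So $P(L)\asymp L^{-\gamma}$ by (3).

Only vertices with $\rho>|x|$ matter. For $x>0$, map $(x,\rho)$ to the red point $(x,\rho-x)$, and $(-x,\rho)$ to the blue point $(\rho-x,x)$. The two colours are independent Poisson processes with intensity $\lambda(p_1+p_2)^{-2}$ on
$$\Omega=\{p\in(0,\infty)^2:1\le p_1+p_2\le L\},$$
which has mass $\lambda\log L$. A red point $p$ is adjacent exactly to the blue points in
$$D(p)=\{p'\in\Omega:\ p_1'>p_1,\ p_2'<p_2\}.$$

Call a red point *extreme* if it does not lie in $D(p)$ for any red $p$. The extreme points form a coordinatewise increasing sequence $p^1,\dots,p^n$. Given such a sequence of red points, put $U=\bigcup_iD(p^i)$. It is the extreme sequence exactly when $\Omega\setminus U$ contains no other red point. In that case, there is no red–blue edge exactly when $U$ contains no blue point.

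These two conditions together have probability $L^{-\lambda}$, whatever the sequence. With $\rho_i=p_1^i+p_2^i$ and $\rho_0=0$, the Mecke formula gives
$$L^\lambda P(L)=1+\sum_{n\ge1}\lambda^n\int_{1<\rho_1<\dots<\rho_n<L}\ \prod_{i=1}^n\frac{\rho_i-\rho_{i-1}}{\rho_i^2}\,d\rho_i .$$
By iteration, the right side equals $\varphi'(L)$, where $\varphi$ solves
$$\varphi(\rho)=\rho+\lambda\int_1^\rho(\rho-r)\,\varphi(r)\,r^{-2}\,dr .$$
Thus $\varphi''=\lambda\varphi/\rho^2$ and $\varphi(1)=\varphi'(1)=1$. If $g>0$ solves $g(g+1)=\lambda$, then
$$\varphi(\rho)=\frac{(1+g)\rho^{1+g}+g\rho^{-g}}{1+2g}.$$
Hence $P(L)\asymp L^{g-\lambda}=L^{-g^2}$, so $\gamma=g^2$. This equals $1$ exactly when $\lambda=2$. ∎

## 6. The second largest component

We now prove Theorem 3. Let $K=ww'$ and $\lambda=\nu/\pi\ge\sqrt2$. Put $\ell_N=N/\log^2N$ if $\lambda=\sqrt2$, and $\ell_N=N^{1/(1+q_*)}$ otherwise. By Proposition 6 and (7),
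$$\Phi(L):=\frac NL\,\psi(L)^2\asymp\begin{cases}N/(L\log^2(2L)),&\lambda=\sqrt2,\\ N/L^{1+q_*},&\lambda>\sqrt2.\end{cases} \tag{8}$$

### 6.1 Reduction to a circle

Let $T=\pi e^{R/2}=N/\lambda$. Give the point with polar coordinates $(r,\vartheta)$ the position $T\vartheta/(2\pi)$ on a circle of length $T$, and the weight $w=\sinh(R/2)/\sinh(r/2)$. Then $\mathbb P(w>W)=W^{-2}$ for $W\ge1$. So the $N$ points have mean measure exactly $2\lambda w^{-3}dx\,dw$ on $\{w\ge1\}$.

For two positions, let $D$ be their arc distance and $\chi=(T/\pi)\sin(\pi D/T)$ their chord distance. Note that $D/2\le\chi\le D$. Let $G'$ join the pairs with $\chi<ww'$. Its subgraph of pairs with $D<ww'$ is the *flat graph*. We need three facts.

**(F1) A.a.s. the hyperbolic random graph equals $G'$.** A.a.s. all weights are at most $N^{2/3}$. Take two such points with $w\ge w'$, so that $e^{-r}=O(w^2/N^2)$. By the hyperbolic law of cosines, they are adjacent exactly when
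$$\chi^2\le e^R\,\frac{\cosh R-\cosh(r-r')}{2\sinh r\sinh r'}=(ww')^2\big(1+O(w^2/N^2)\big).$$
The graphs can disagree on this pair only if $w'=(\chi/w)(1+O(w^2/N^2))$. Given $\chi$ and $w$, this has probability $O(w^4/(\chi^2N^2))$, and it is impossible unless $\chi\ge w/2$. Averaging over positions gives $O(w^3/N^3)$. Since $\mathbb E[w^3;\,w\le N^{2/3}]=O(N^{2/3})$, the expected number of such disagreements is $O(N^{-1/3})$.

**(F2) If $L=O(N/\log^2N)$, then a.a.s. every edge of $G'$ with $D\le L$ is flat.** The product $ww'$ has density $4p^{-3}\log p$ on $p\ge1$, and $D-\chi=O(D^3/N^2)$. So, given the positions, $\mathbb P(\chi<ww'\le D)=O(N^{-2}\log N)$. The expected number of exceptions is $O(L\log N/N)=o(1)$.

**(F3) On a region containing at most $2/3$ of the total mass, every event has probability at most $C$ times its probability under the Poisson process with the same mean measure.** Suppose the region contains a fraction $p$ of the mass. The likelihood ratio at a configuration of $k$ points is
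$$\frac{\mathbb P(\mathrm{Po}((1-p)N)=N-k)}{\mathbb P(\mathrm{Po}(N)=N)},$$
which is bounded by Stirling's formula.

### 6.2 Upper bound

Lemma 7(a) holds in $G'$. Indeed, label two interleaving edges $p_1p_3$ and $p_2p_4$ so that $p_2$ lies on the shorter arc of the first and $p_3$ on the shorter arc of the second. The same proof then applies.

It follows that two distinct components lie in disjoint arcs. Otherwise an edge of one would separate two vertices of the other, and would interleave with an edge of a path between them. So one of $\mathcal C_1,\mathcal C_2$ lies in a half-circle.

Suppose a component lies in a half-circle and its span has length in $[8L,16L)$. Unroll the circle periodically onto the line. The proof of Lemma 7(b) gives an $L$-cut of the flat graph at each end of the span. There are $O(N/L)$ possible pairs of blocks for these cuts. For each pair, the two cut events depend on disjoint arcs of total length at most $6L\le T/2$. By (F3), such a component exists with probability at most $C\Phi(L)$.

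Fix a large constant $a$ and sum (8) over dyadic $L\ge a\ell_N/16$. With probability $1-O(1/a)$, every component lying in a half-circle has span shorter than $a\ell_N$. By the Chernoff bound, a.a.s. every arc of that length carries at most $4\lambda a\ell_N$ vertices. Hence
$$\limsup_{N\to\infty}\mathbb P(|\mathcal C_2|>4\lambda a\ell_N)=O(1/a).$$

### 6.3 Lower bound

Given $L$, call a vertex *light* if $w\le\sqrt L/2$, and *heavy* otherwise.

**Lemma 11.** *For all large $L$, with probability at least $c$, the light vertices of $\Gamma$ over $[-L,L]$ induce a graph with a component of size at least $cL$.*

*Proof.* Fix a small $\delta>0$, and put $\ell=\delta^4L$ and $I=[-2\ell,2\ell]$. The following regions have total mass $O(\delta)$:

- points over $I$ with $w>\delta\sqrt L$;
- points at distance $D\ge\delta L$ from $I$ with $w>D/(\delta\sqrt L)$;
- heavy points within distance $\delta L$ of $I$.

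If they are empty, all vertices over $I$ and all their neighbours are light and lie over $[-L,L]$.

By Theorem 2 and the ergodic theorem, with probability tending to $1$, at least $c\ell$ vertices over $[-\ell,\ell]$ lie in infinite components. A bridge at scale $\ell$ exists with probability $p_0$. For small $\delta$ and large $L$, all these events hold together with probability at least $p_0/2$.

From each of those $c\ell$ vertices, follow a path until it first leaves the open interval spanned by the bridge. Its last edge either ends at an endpoint of the bridge or interleaves with the bridge. By Lemma 7(a), the vertex is connected to the bridge through light vertices over $[-L,L]$. ∎

Fix a small $\varepsilon>0$ and put $L=\lceil\varepsilon\ell_N\rceil$. Take $n=\lfloor T/(16L)\rfloor$ consecutive arcs $I_1,\dots,I_n$ of length $8L$. Note that $n\to\infty$.

Call $I_j$ *shielded* if every vertex satisfies
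$$w\le\frac{\max(L,\operatorname{dist}(x,I_j))}{2\sqrt L}.$$
This depends only on the heavy vertices. Edges of $G'$ satisfy $D<2ww'$. So, as in Lemma 4, every edge of $G'$ with an endpoint over a shielded arc has $D<L$.

Identify $I_j$ with $[-4L,4L]$. Call it *good* if the flat graph on the light vertices has the following properties:

- it has an $L$-cut in $[-3L,-2L-1]$;
- it has an $L$-cut in $[2L+1,3L]$;
- its restriction to $[-L,L]$ has a component of size at least $cL$, with $c$ as in Lemma 11.

We first estimate these events for the Poisson process. The region that must be empty for $I_j$ to be shielded has mass at most $48\lambda$. For $i\ne j$, the two regions intersect in mass at most
$$4\lambda L\int\frac{dx}{\max(L|i-j|,\operatorname{dist}(x,I_i))^2}=O\Big(\frac1{|i-j|}\Big).$$
So the number of shielded arcs has mean at least $e^{-48\lambda}n$ and variance $O(n\log n)$. It is therefore a.a.s. at least $cn$.

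The three conditions for goodness are independent, and deleting heavy vertices preserves cuts. So each arc is good with probability at least $c\psi(L)^2$, independently of the other arcs and of the heavy vertices. By (8), $n\psi(L)^2\ge c/\varepsilon$ for large $N$. Chebyshev's inequality shows that at least two arcs are both good and shielded, except with probability $O(\varepsilon)+o(1)$.

This event depends only on the heavy vertices and the vertices over a half-circle. By (F3), the same bound holds for the $N$ independent points.

An arc that is good and shielded carries no heavy vertex. On the event in (F2), no edge of $G'$ leaves the interval between its two cuts. Two such arcs therefore contain two distinct components of $G'$, each of size at least $cL$. By (F1),
$$\limsup_{N\to\infty}\mathbb P(|\mathcal C_2|<c\varepsilon\ell_N)=O(\varepsilon).$$
This completes the proof of Theorem 3. ∎

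## References

1. M. Aizenman and C. M. Newman, Discontinuity of the percolation density in one dimensional $1/|x-y|^2$ percolation models, *Comm. Math. Phys.* 107 (1986).
2. M. Bode, N. Fountoulakis and T. Müller, On the largest component of a hyperbolic model of complex networks, *Electron. J. Combin.* 22(3) (2015), P3.24.
3. E. Candellero and N. Fountoulakis, Clustering and the hyperbolic geometry of complex networks, arXiv:1309.0459.
4. N. Fountoulakis and T. Müller, Law of large numbers for the largest component in a hyperbolic model of complex networks, *Ann. Appl. Probab.* 28 (2018), 607–650; arXiv:1604.02118.
5. P. Gracar and B. Lees, Rainbow percolation, arXiv:2608.12954.
6. P. Groeneboom, Limit theorems for convex hulls, *Probab. Theory Related Fields* 79 (1988).
7. L. Gugelmann, K. Panagiotou and U. Peter, Random hyperbolic graphs: degree sequence and clustering, *ICALP* 2012.
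8. J.-P. Kahane, *Some Random Series of Functions*, 2nd ed., Cambridge University Press, 1985.
9. M. Kiwi and D. Mitsche, On the second largest component of random hyperbolic graphs, arXiv:1712.02828.
10. D. Krioukov, F. Papadopoulos, M. Kitsak, A. Vahdat and M. Boguñá, Hyperbolic geometry of complex networks, *Phys. Rev. E* 82 (2010), 036106.
11. G. Last and M. Penrose, *Lectures on the Poisson Process*, Cambridge University Press, 2018.
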